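\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\f}{\frac}
\newcommand{\les}{\lesssim}
\newcommand{\RR}{\mathbb R}
\newcommand{\Si}{\mathcal S_\infty}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathsf p}

\begin{document}

\title[Riesz transforms and Hardy spaces on stratified groups]{Riesz transform characterizations of Hardy spaces on stratified Lie groups and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-(X_1^2+\dots+X_n^2)$ be a sub-Laplacian on a stratified Lie group $G$, with Riesz transforms
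\[
X_{i_1}\cdots X_{i_m}L^{-m/2},\qquad m=0,1,2,\ldots.
\]
We prove that for every $0<p\le 1$ finitely many of these operators characterize the Hardy space $H^p(G)$, and that the orders $m\le1$ suffice when $p$ is close to $1$. The case $p=1$ is a conjecture of Christ and Geller. As applications, we obtain an F.~and M.~Riesz theorem and the Fefferman--Stein decomposition of BMO on every stratified group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the statement of main results}

Let $G$ be a stratified Lie group, with Lie algebra $V_1\oplus\dots\oplus V_r$, dilations $\delta_t$ and homogeneous dimension $Q$. The Hardy spaces $H^p(G)$, $0<p\le1$, were described by Folland and Stein \cite{FoS} through maximal functions, atoms and square functions. On $\RR^n$ there is an older description, which goes back to Stein and Weiss \cite{SW} and Fefferman and Stein \cite{FS}. An integrable function belongs to $H^1$ exactly when its Riesz transforms are integrable, and $H^p$ is characterized in a similar way by the Riesz transforms up to an order depending on $p$.

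\medskip

We fix a basis $X_1,\dots,X_n$ of $V_1$, regarded as left-invariant vector fields, and study the operators
\[
L=-\sum_{j=1}^nX_j^2,\qquad R_j=X_jL^{-1/2},\qquad R_I=X_IL^{-|I|/2}.
\]
Here $I=(i_1,\dots,i_m)$ is a word of length $|I|=m\geq 0$ and $X_I=X_{i_1}\cdots X_{i_m}$. Thus $R_\emptyset$ is the identity.

The Euclidean proofs use the subharmonicity of small powers of harmonic gradients. That argument is not available on $G$, because $X_j$ does not commute with $L$. Following work of Janson \cite{Ja} on martingales, Uchiyama \cite{U1,U2} found a constructive proof on $\RR^n$ for $p$ equal or close to $1$. Christ and Geller \cite{CG} carried his construction over to homogeneous groups. They obtained a sufficient condition for a family of singular integrals to characterize $H^1$, verified it for the Riesz transforms on the Heisenberg groups, and conjectured that the Riesz transforms characterize $H^1$ on every stratified group. Upper bounds for $R_j$ are now known in a very precise form; see \cite{MWZ}. The reverse estimate is of a different nature, and it fails in several settings of exponential growth \cite{SV,BL}. To our knowledge, the following two questions have remained open:
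\begin{itemize}
\item whether $f,R_1f,\dots,R_nf\in L^1(G)$ implies $f\in H^1(G)$ on an arbitrary stratified group;
\item whether Riesz transforms of higher order characterize $H^p(G)$ for $p$ close to $0$, even on the Heisenberg groups.
\end{itemize}

We answer both questions affirmatively. Our starting point is an idea of Bui and Duong \cite[Lemma 2.5]{BD} for the discrete Laplacian on $\mathbb Z$. When the kernel of a semigroup decays too slowly for the purpose at hand, one can work with its time derivatives of high order, since each derivative supplies one more power of decay. We apply this to the Poisson semigroup $P_t=e^{-t\sqrt L}$. The results are as follows.

\begin{enumerate}
\item \textit{Riesz transforms of first order:} There is $q<1$ such that
\[
\sup_{t>0}|P_tf|\les \MM_q\Big(|f|+\sum_{j=1}^n|R_jf|\Big),\qquad f\in L^2(G),
\]
where $\MM_q$ is the Hardy--Littlewood maximal operator of exponent $q$. Hence the $R_j$ characterize $H^p(G)$ for $q<p\le1$ (Theorem \ref{thm-first}). We replace subharmonicity by an integral inequality whose weight is a power of an arbitrary positive Poisson integral. The decay of the higher time derivatives of $P_t$ is what makes such weights manageable. As in \cite{U1,CG}, we also need to recover the vector $(f,R_1f,\dots,R_nf)$ from its projection onto any hyperplane.

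\item \textit{Riesz transforms of higher order:} For every $0<p\le1$ there is $m$ such that
\[
\|f\|_{H^p(G)}\sim\sum_{|I|\le m}\|R_If\|_p,\qquad f\in L^2(G),
\]
and finiteness of either side implies that of the other (Theorem \ref{thm-higher}). For small $p$ the first order does not suffice, already on $\RR^2$ \cite{W}. The proof uses functions with one-sided spectrum, a device which appears on $\RR^n$ in \cite{Ca,CD}. We apply it along one-parameter subgroups, one layer at a time, starting from $V_r$.

\item \textit{The space $H^1$ and its dual:} If $f$ and all $R_jf$ are finite measures, then $f\in H^1(G)$ (Theorem \ref{thm-CG}). This contains the conjecture of Christ and Geller. By duality, $\mathrm{BMO}=L^\infty+\sum_jR_j^*L^\infty$ (Theorem \ref{thm-BMO}).
\end{enumerate}

We do not determine the best values of $q$ and $m$.

Section 2 contains the kernel estimates and the inversion of the operators $L^{1/2}+X$. Transforms of first order are treated in Section 3, and those of higher order in Section 4. The applications are given in Section 5.

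\medskip

The notation $A\les B$ means $A\le CB$, and $A\sim B$ means $A\les B\les A$. Constants may depend on $G$, $L$ and the fixed exponents.

\section{Kernel estimates for the Poisson semigroup and a functional calculus of $L$}

The following notation is used throughout.
\begin{itemize}
\item $V_1$ carries the norm for which the $X_j$ are orthonormal. The Carnot--Carath\'eodory distance is $d(x,y)=|y^{-1}x|$, its balls are $B(x,t)$, and $e$ is the identity of $G$.
\item $f*\varphi(x)=\int f(y)\varphi(y^{-1}x)\,dy$ and $\varphi_t=t^{-Q}\varphi\circ\delta_{1/t}$.
\item $Y_j$ is the right-invariant vector field which agrees with $X_j$ at $e$. The topology of the Schwartz space $\mathcal S$ is given by the norms
\[
\|\varphi\|_{(k)}=\sum_{|I|\le k}\sup_x\,(1+|x|)^k|Y_I\varphi(x)|.
\]
\item $\Si$ consists of the Schwartz functions orthogonal to all polynomials. It is a closed two-sided convolution ideal of $\mathcal S$, and it is dense in $L^2$.
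\item $\MM$ is the uncentred maximal operator and $\MM_qf=(\MM|f|^q)^{1/q}$.
\item On $G\times(0,\infty)$ we put $\nabla=(\partial_t,X_1,\dots,X_n)$, $\Delta=\partial_t^2-L$ and $d\mu=t^{-Q-1}dx\,dt$.
\end{itemize}

For $z=(x,t)$ and $z'=(y,s)$ let
\[
D(z,z')=\f{\max\{t,s\}+d(x,y)}{\min\{t,s\}}.
\]
Both $D$ and $\mu$ are invariant under left translations and dilations. A direct computation gives
\begin{equation}\label{eq-D}
D(z,z'')\le D(z,z')D(z',z''),\qquad \int D(z,z')^{-Q-1}d\mu(z')\les1.
\end{equation}

\subsection{A functional calculus of $L$}

We recall two standard facts. Part (a) follows from Hulanicki's theorem \cite{Hu}; the moments vanish because the kernel lies in $L^j\mathcal S$ for every $j$. Part (b) follows from the Taylor inequality of \cite[Chapter 1]{FoS}, applied to the factor with the larger scale.

\begin{lemma}\label{lem-standard}
\begin{enumerate}[\rm(a)]
\item If $\omega\in C_c^\infty(0,\infty)$, then $\omega(t\sqrt L)f=f*(\kappa^\omega)_t$, where $\kappa^\omega\in\Si$ depends continuously on $\omega$ and $\kappa^\omega(x^{-1})=\kappa^\omega(x)$.
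\item Given $k$ and $M$, there is $k'$ such that for $\varphi,\psi\in\Si$ and $t>0$,
\[
\|\varphi*\psi_t\|_{(k)}+\|\psi_t*\varphi\|_{(k)}\les\min\{t,1/t\}^M\|\varphi\|_{(k')}\|\psi\|_{(k')}.
\]
For $\varphi\in\Si$ and $\psi\in\mathcal S$ the same holds with the factor $\min\{1,t^{-M}\}$.
\end{enumerate}
\end{lemma}

In particular, for $\varphi,\psi$ in a bounded subset of $\Si$ and every $M$,
\begin{equation}\label{eq-orth}
|\varphi_s*\psi_t(y^{-1}x)|\les s^{-Q}D((x,t),(y,s))^{-M}.
\end{equation}

From now on $\omega\ge0$ is a fixed function in $C_c^\infty(0,\infty)$ with $\int_0^\infty\omega(t)^2\,dt/t=1$, and $\kappa=\kappa^\omega$. By (a) there is $\widetilde\kappa\in\Si$ with $\kappa=\kappa*\widetilde\kappa$. The spectral theorem and the symmetry of $\kappa$ give
\begin{equation}\label{eq-Calderon}
f=\int_0^\infty f*\kappa_t*\kappa_t\,\f{dt}t=\int_0^\infty \kappa_t*\kappa_t*f\,\f{dt}t
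\end{equation}
in $L^2$. If $f\in\Si$, both integrals converge in $\Si$ by (b). Applying $L^\alpha$ or $P_s$ to the first integral, we see that these operators act continuously on $\Si$ for all $\alpha\in\RR$ and $s>0$.

We call a continuous linear operator $K$ on $\Si$ \textit{admissible} if it commutes with left translations and with dilations. Such an operator satisfies $K(g*\varphi_t)=g*(K\varphi)_t$ for $g,\varphi\in\Si$. Each $R_I$ is admissible.

\subsection{Poisson kernel estimates}

By subordination and the two-sided Gaussian bounds for the heat kernel \cite{VSC}, the kernel $\pp_t$ of $P_t$ satisfies
\begin{equation}\label{eq-Poisson}
\pp_t(x)\sim\f{t}{(t+|x|)^{Q+1}}.
\end{equation}
Hence, if $w>0$ is bounded and $h(x,t)=P_tw(x)$, then
\begin{equation}\label{eq-Harnack}
h(z')\les D(z,z')^{Q+2}h(z),\qquad h(x,s)\les\f st\,h(x,t)\quad(t\le s).
\end{equation}
Let $g\in\mathcal S$. By the spectral theorem and the Sobolev embedding \cite{Fo}, the map $t\mapsto X_I\partial_t^kP_tg$ is continuous from $[0,\infty)$ to $L^2\cap L^\infty$, and
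\begin{equation}\label{eq-apriori}
\|X_I\partial_t^kP_tg\|_\infty\le C_{g,I,k}(1+t)^{-|I|-k-Q/2}.
\end{equation}

The decay in \eqref{eq-Poisson} is too slow to absorb the growth allowed by \eqref{eq-Harnack}. The next lemma, modelled on \cite[Lemma 2.5]{BD}, gains one power of $D$ for each time derivative.

\begin{lemma}\label{lem-time}
Let $N\ge1$ and let $K$ be admissible. For $g\in\Si$ and $z=(x,t)$,
\[
t^{N+1}|\nabla\partial_t^NP_tKg(x)|\le C\int D(z,(y,s))^{-N}|P_sg(y)|\,d\mu(y,s).
\]
The constant is uniform when $K$ ranges over an equicontinuous family.
\end{lemma}

\begin{proof}
By invariance we take $z=(e,1)$. For $j\in\{N,N+1\}$ and $\xi>0$ write
\[
\xi^je^{-\xi}=\int_0^\infty\omega_{j,a}(a\xi)\,\f{da}a,\qquad \omega_{j,a}(\xi)=(\xi/a)^je^{-\xi/a}\omega(\xi)^2.
\]
Every derivative of $\omega_{j,a}$ is $O(a^{-j})$ as $a\to\infty$ and vanishes faster than any power of $a$ as $a\to0$. A horizontal derivative of a kernel at scale $a$ produces a factor $a^{-1}$. So each component of $\nabla\partial_t^NP_t$ at $t=1$ has a kernel $\int_0^\infty(\zeta^a)_a\,da/a$, where the functions $\max\{a,1/a\}^{N+1}\zeta^a$ form a bounded subset of $\Si$.

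Let $\eta\in\Si$ be the kernel associated with $e^\xi\omega(\xi)^2$. By \eqref{eq-Calderon},
\[
Kg=\int_0^\infty P_sg*(K\eta)_s\,\f{ds}s.
\]
By \eqref{eq-orth}, the left side of the assertion is at most a constant times
\[
\int\Big(\int_0^\infty\max\{a,1/a\}^{-N-1}D((e,a),(y,s))^{-N}\f{da}a\Big)|P_sg(y)|\,d\mu(y,s).
\]
It remains to use $D(z,z')\le\max\{a,1/a\}D((e,a),z')$, which follows from \eqref{eq-D}.
\end{proof}

\subsection{The operators $L^{1/2}+X$}

\begin{proposition}\label{prop-inverse}
For $X\in V_1$ with $|X|\le1$, the operator $E_X=L^{1/2}+X$ is a bijection of $\Si$. The inverses $E_X^{-1}$ form an equicontinuous family.
\end{proposition}

\begin{proof}
If $G=\RR$, use the Fourier transform. Assume $Q\ge2$. We work with real functions, and all constants below are independent of $X$.

\medskip
\noindent\textbf{Step 1: a fundamental solution.}
Let $\mathcal H$ be the completion of $C_c^\infty(G)$ in the norm $\|L^{1/4}u\|_2$. It embeds in $L^{2Q/(Q-1)}$; see \cite{Fo}. From $\|Xu\|_2\le\|L^{1/2}u\|_2$, duality and interpolation we get
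\[
|\langle Xu,u'\rangle|\le\|u\|_{\mathcal H}\|u'\|_{\mathcal H}.
\]
Moreover $\langle Xu,u\rangle=0$. By the Lax--Milgram theorem, for each $\varphi\in L^{2Q/(Q+1)}$ the equation $E_Xu=\varphi$ has a unique solution in $\mathcal H$, and
\begin{equation}\label{eq-LM}
\|u\|_{2Q/(Q-1)}\les\|\varphi\|_{2Q/(Q+1)}.
\end{equation}
By uniqueness the solution operator is left-invariant and homogeneous. Thus $u=\varphi*\Gamma$ for $\varphi\in C_c^\infty$, where $\Gamma$ is a distribution homogeneous of degree $1-Q$.

For such $\varphi$, the function $Y_Iu$ is the solution with datum $Y_I\varphi$. Therefore $v(\cdot,t)=P_tu$ is continuous in $t\ge0$ with values in $C^\infty(G)$. As $\partial_t^2v=Lv$, the function $v$ is smooth on $G\times[0,\infty)$. It satisfies $-\partial_tv+Xv=\varphi$ at $t=0$.

\medskip
\noindent\textbf{Step 2: estimates at the boundary.}
Call $v$ a local solution if it is smooth on a relatively open subset of $G\times[0,\infty)$, satisfies $\Delta v=0$ there, and satisfies $\partial_tv=Xv$ at $t=0$. For a cutoff function $\chi$ supported in that set,
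\[
\iint\nabla v\cdot\nabla(\chi^2v)=-\int_{t=0}\chi^2vXv=\int_{t=0}\chi(X\chi)v^2=-\iint\partial_t\big(\chi(X\chi)v^2\big).
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq-Cacc}
\|\nabla v\|_{L^2(O)}\les\|v\|_{L^2(O')}
\end{equation}
whenever $O\Subset O'$ are bounded relatively open sets and $v$ is a local solution on $O'$.

By H\"ormander's subelliptic estimate \cite{Ho}, there is $\sigma>0$ such that $\|v\|_2+\|\nabla v\|_2$ locally controls the Euclidean Sobolev norm of $v$ in $L^2_tH^\sigma_x$. In exponential coordinates, let $\vartheta$ be the inverse Fourier transform of $(1+|\xi|^2)^{\sigma/2}$, multiplied by a cutoff function which equals $1$ near $e$. The operator $Jv=\vartheta*v$ is a properly supported elliptic pseudodifferential operator of order $\sigma$ in $x$.

Being a convolution on the left, $J$ commutes with $L$ and $X$. Hence it maps local solutions to local solutions on slightly smaller sets. If the support of $\vartheta$ is small, \eqref{eq-Cacc} yields $\|Jv\|_{L^2(O)}\les\|v\|_{L^2(O')}$. Given $j$, we take this support small enough to iterate $j$ times. By ellipticity of $J^j$, the norm $\|v\|_{L^2(O')}$ controls the norm of $v$ in $L^2_tH^{j\sigma}_x$ on $O$.

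Each $Y_Iv$ is also a local solution, so \eqref{eq-Cacc} controls $\partial_tY_Iv$ as well. Taking traces and using the Sobolev embedding, we obtain
\begin{equation}\label{eq-trace}
|X_Iv(x,0)|\le C_{I,O,O'}\|v\|_{L^2(O')},\qquad(x,0)\in O.
\end{equation}

\medskip
\noindent\textbf{Step 3: conclusion.}
Let $\varphi\in C_c^\infty(B(e,1/2))$ and $|x|=1$. By \eqref{eq-LM} and \eqref{eq-trace}, $|\varphi*X_I\Gamma(x)|\le C_I\|\varphi\|_2$. So every $X_I\Gamma$ is square integrable near the unit sphere. Thus $\Gamma$ is smooth away from $e$, with bounds uniform in $X$. No nonzero distribution supported at $e$ has degree $1-Q$, and hence $\Gamma$ is a locally integrable function.

A homogeneous partition of unity gives $\Gamma=\int_0^\infty\zeta_t\,dt$, with $\zeta$ in a bounded subset of $C_c^\infty(G)$. By Lemma \ref{lem-standard}(b), the maps $\varphi\mapsto\varphi*\Gamma$ are equicontinuous on $\Si$. By density and uniqueness in $\mathcal H$, they are two-sided inverses of the $E_X$.
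\end{proof}

\begin{remark}
Invertibility results of this kind can also be derived from the Rockland theorem for nondifferential convolution operators \cite{Gl,CGGP}. The argument above avoids representation theory and gives the uniformity in $X$ directly.
\end{remark}

\section{Hardy spaces and Riesz transforms of first order}

For $0<p\le1$, the space $H^p(G)$ consists of the $f\in\mathcal S'$ for which
\[
\|f\|_{H^p}=\Big\|\sup_{t>0}|e^{-tL}f|\Big\|_p<\infty.
\]
We take the following facts from \cite{Fo,FoS}. The space $H^1$ is contained in $L^1$, and its dual is BMO. Each $R_I$ is bounded on $L^2$ and on $H^p$. Finally,
\begin{equation}\label{eq-Hp}
\|f\|_p\le\|f\|_{H^p}\les\Big\|\sup_{t>0}|P_tf|\Big\|_p,\qquad f\in L^2.
\end{equation}
The last inequality holds because a suitable average $\int_1^\infty\eta(s)\pp_s\,ds$ is a Schwartz function generating a commutative approximate identity; see \cite[Chapter 4]{FoS}.

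\begin{theorem}\label{thm-first}
There exists $q\in(0,1)$, depending only on $G$ and $L$, such that for every $f\in L^2(G)$,
\begin{equation}\label{eq-pointwise}
\sup_{t>0}|P_tf|\les\MM_q\Big(|f|+\sum_{j=1}^n|R_jf|\Big)\quad\text{a.e.}
\end{equation}
Consequently, for $q<p\le1$ and $f\in L^2(G)$,
\[
\|f\|_{H^p}\sim\|f\|_p+\sum_{j=1}^n\|R_jf\|_p.
\]
\end{theorem}

We prepare the proof with a weighted inequality. Until the last paragraph of this section, $f\in\Si$ is real and
\[
F=(F_0,\dots,F_n)=(f,R_1f,\dots,R_nf),\qquad U(x,t)=P_tF(x).
\]

\subsection{A weighted inequality}

For a unit vector $\nu\in\RR^{n+1}$, let $\Pi_\nu$ be the orthogonal projection onto $\nu^\perp$.

\begin{lemma}\label{lem-recover}
There are matrices $K_\nu$ of admissible operators, independent of $f$ and equicontinuous in $\nu$, such that $F=K_\nu\Pi_\nu F$.
\end{lemma}

\begin{proof}
Write $\nu=(\nu_0,\nu')$ and $F=\sigma\nu+g$, where $\sigma=\nu\cdot F$ and $g=\Pi_\nu F$. Sums run over $1\le j\le n$.

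\medskip
\noindent\textbf{Case 1: $|\nu_0|\ge|\nu'|$.} Put $X=\nu_0^{-1}\sum\nu_jX_j$. The identity $L^{1/2}F_0+\sum X_jF_j=0$ becomes
\[
\sigma=-\nu_0^{-1}E_X^{-1}\Big(L^{1/2}g_0+\sum X_jg_j\Big).
\]

\noindent\textbf{Case 2: $|\nu_0|<|\nu'|$.} Put $c_j=-\nu_0\nu_j/|\nu'|^2$ and $X=\sum c_jX_j$. Then $E_XL^{-1/2}f=F_0+\sum c_jF_j$. The vector $(1,c_1,\dots,c_n)$ is orthogonal to $\nu$, so
\[
f=L^{1/2}E_X^{-1}\Big(g_0+\sum c_jg_j\Big).
\]

In both cases $|X|\le1$, the coefficients are bounded, and the displayed formula determines $F$ from $g$. Proposition \ref{prop-inverse} gives the assertion.
\end{proof}

Set $W(x,t)=(1+t+|x|)^{-Q-1/4}$.

\begin{proposition}\label{prop-weighted}
Let $w>0$ be bounded, $h(x,t)=P_tw(x)$ and $1\le\gamma\le5/4$. Define
\[
T=t\,|\nabla U-\gamma\,U\otimes\nabla\log h|=t\,h^\gamma|\nabla(h^{-\gamma}U)|.
\]
Then, with a constant independent of $f$, $w$ and $\gamma$,
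\begin{equation}\label{eq-weighted}
\iint t^2|\nabla U|^2h^{-\gamma}W\,\f{dx\,dt}t\les\iint T^2h^{-\gamma}W\,\f{dx\,dt}t.
\end{equation}
\end{proposition}

\begin{proof}
Put $M=3Q+2$ and $A_N=t^{N+1}|\nabla\partial_t^NU|$.

\medskip
\noindent\textbf{Step 1.} We claim that if $N$ is large enough in terms of $Q$, then
\begin{equation}\label{eq-high}
A_N(z)^2h(z)^{-\gamma}\les\int D(z,z')^{-M}\,T(z')^2h(z')^{-\gamma}\,d\mu(z').
\end{equation}
We may assume that $z=(e,1)$ and $h(z)=1$. For $R=2,4,8,\ldots$ let $\Omega_R=B(e,R)\times(1/R,R)$. Then $D(z,\cdot)\le2R^2$ on $\Omega_R$, and $D(z,\cdot)\ge R$ off $\Omega_R$. In this step the exponents denoted by $c$ depend only on $Q$. By \eqref{eq-Harnack}, $h^{\pm\gamma}\les R^c$ on $\Omega_R$.

Let $b=h^{-\gamma}U$, and let $b_0$ be its mean over $\Omega_2$. Choose a unit vector $\nu$ with $\Pi_\nu b_0=0$. Then
\[
|\Pi_\nu U|\le h^\gamma|b-b_0|.
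\]
We apply the Poincar\'e inequality on balls of $G$ \cite{Je} and on intervals, and compare the means of $b$ over $\Omega_2$ and $\Omega_R$. This gives
\[
\iint_{\Omega_R}|b-b_0|^2\,dx\,dt\les R^c\iint_{\Omega_R}|\nabla b|^2\,dx\,dt.
\]
It follows that
\[
\int_{\Omega_R}|\Pi_\nu U|\,d\mu\les R^c\Big(\int_{\Omega_R}D(z,\cdot)^{-M}T^2h^{-\gamma}d\mu\Big)^{1/2}.
\]
Since $P_s\Pi_\nu F=\Pi_\nu U(\cdot,s)$, Lemmas \ref{lem-recover} and \ref{lem-time} show that, uniformly in $\nu$,
\[
A_N(z)\les\sum_RR^{-N}\int_{\Omega_R}|\Pi_\nu U|\,d\mu.
\]
Taking $N>c$ proves \eqref{eq-high}.

\medskip
\noindent\textbf{Step 2.} By \eqref{eq-apriori} we can integrate $N$ times from $t=\infty$, which gives
\[
t|\nabla U(x,t)|\les\int_t^\infty\f ts\,A_N(x,s)\,\f{ds}s\les\Big(\int_t^\infty\Big(\f ts\Big)^{7/4}A_N(x,s)^2\,\f{ds}s\Big)^{1/2}.
\]
Use the second estimate in \eqref{eq-Harnack} and $\gamma\le5/4$. The left side of \eqref{eq-weighted} is then at most a constant times
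\begin{equation}\label{eq-middle}
\iint A_N(x,s)^2h(x,s)^{-\gamma}\,\widetilde W(x,s)\,\f{dx\,ds}s,\qquad \widetilde W(x,s)=\int_0^s\Big(\f ts\Big)^{1/2}W(x,t)\,\f{dt}t.
\end{equation}

For $t\le s$ we have
\[
s^{-Q}\int_{B(x,s)}W(y,t)\,dy\les(s/t)^{1/4}W(x,s).
\]
Indeed, if $1+|x|\ge4s$, then $W(y,t)\les W(x,s)$ on the ball. Otherwise $W(x,s)\sim s^{-Q-1/4}$, while $\int_GW(y,t)\,dy\les t^{-1/4}$. Hence the mean of $\widetilde W(\cdot,s)$ over $B(x,s)$ is at most a constant times $W(x,s)$.

Fix $z'=(x',s')$ and write $z=(x,s)$. The function $D(\cdot,z')$ varies by a bounded factor on $B(x,s)\times\{s\}$, and $s^QW(z)\le D(z,z')^{2Q+1}(s')^QW(z')$. By Fubini's theorem and \eqref{eq-D},
\[
\iint D(z,z')^{-M}\widetilde W(z)\,\f{dx\,ds}s\les\int D(z,z')^{-M}s^QW(z)\,d\mu(z)\les(s')^QW(z').
\]
Inserting \eqref{eq-high} into \eqref{eq-middle} now gives \eqref{eq-weighted}.
\end{proof}

\subsection{The maximal inequality}

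\begin{proof}[Proof of Theorem \ref{thm-first}]
Let $\gamma\in(1,5/4]$, to be chosen below. For $\varepsilon>0$ put
\[
q=\f2{1+\gamma},\qquad w=(|F|^2+\varepsilon^2)^{q/2},\qquad h=P_tw,\qquad\Psi=|U|^2h^{-\gamma}.
\]
Then $\Psi(\cdot,0)\le w$. Also $h\ge\varepsilon^q$ and $w-\varepsilon^q\in\mathcal S$. By \eqref{eq-apriori}, $\Psi$ is smooth up to $t=0$, its derivatives are in $L^2(G)$ for each $t$, and $\Psi\to0$ uniformly as $t\to\infty$. Moreover
\[
|\Delta\Psi|+|\nabla U|^2+t^{-2}T^2\le C_{f,\varepsilon}(1+t)^{-2-Q}.
\]
So all the integrals below converge absolutely.

Since $U$ and $h$ are harmonic,
\[
t^2\Delta\Psi=h^{-\gamma}\Big[2T^2-\gamma(\gamma-1)t^2|U|^2|\nabla\log h|^2\Big].
\]
Using $\gamma t|U||\nabla\log h|\le t|\nabla U|+T$, we find
\begin{equation}\label{eq-Laplacian}
t^2\Delta\Psi\ge2h^{-\gamma}\Big[T^2-(\gamma-1)\big(t^2|\nabla U|^2+T^2\big)\Big].
\end{equation}

Next we derive a Green formula. For $\rho\ge1$ let
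\[
\mathcal G_\rho(x,t)=\int_{|t-\rho|}^{t+\rho}\pp_{\rho+\tau}(x)\,d\tau,\qquad\beta(\tau,t)=\int_G\pp_{\rho+\tau}(x)\Psi(x,t)\,dx.
\]
Then $\int_G\pp_{\rho+\tau}\Delta\Psi\,dx=(\partial_t^2-\partial_\tau^2)\beta$. We integrate this over the region $\{t+\tau>\rho,\ |t-\tau|<\rho\}$, using the coordinates $t\pm\tau$. The result is
\begin{equation}\label{eq-Green}
\iint\mathcal G_\rho\,\Delta\Psi\,dx\,dt=2\int_G\pp_{2\rho}(x)\Psi(x,0)\,dx-2\int_G\pp_\rho(x)\Psi(x,\rho)\,dx.
\end{equation}
By \eqref{eq-Poisson}, $\mathcal G_\rho(x,t)\sim t\rho(t+\rho+|x|)^{-Q-1}$. Therefore
\[
\mathcal G:=\int_1^\infty\mathcal G_\rho\,\rho^{-5/4}d\rho\sim tW.
\]
By \eqref{eq-Laplacian} and Proposition \ref{prop-weighted}, there are $c_1,c_2>0$, depending only on $G$ and $L$, such that
\[
\iint\mathcal G\,\Delta\Psi\,dx\,dt\ge\big(c_1-c_2(\gamma-1)\big)\iint T^2h^{-\gamma}W\,\f{dx\,dt}t.
\]
Fix $\gamma\in(1,5/4]$ with $c_2(\gamma-1)\le c_1$. Then \eqref{eq-Green} implies
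\[
\int_1^\infty\!\!\int_G\pp_\rho(x)\Psi(x,\rho)\,dx\,\f{d\rho}{\rho^{5/4}}\le\int_1^\infty P_{2\rho}w(e)\,\f{d\rho}{\rho^{5/4}}\les\MM w(e).
\]

On $B(e,1)\times(1,3)$ we have $h\les\MM w(e)$. The interior estimate for the hypoelliptic equation $\Delta U=0$ thus gives
\[
|U(e,2)|^2\les\int_1^3\!\!\int_{B(e,1)}|U|^2\,dx\,dt\les\MM w(e)^{1+\gamma}\le\big(\MM(|F|^q)(e)+\varepsilon^q\big)^{2/q}.
\]
Let $\varepsilon\to0$, then translate and dilate. This proves \eqref{eq-pointwise} for real $f\in\Si$.

For real $f\in L^2$, take real $f_i\in\Si$ converging to $f$ in $L^2$, with Riesz systems $F^{(i)}\to F$ in $L^2$. Then $P_tf_i\to P_tf$ pointwise, and $\MM(|F^{(i)}-F|^q)\to0$ in $L^{2/q}$. Passing to a subsequence gives \eqref{eq-pointwise}. The $R_j$ preserve real functions, so the complex case follows. The norm equivalence is a consequence of \eqref{eq-Hp}, the maximal theorem and the boundedness of $R_j$ on $H^p$.
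\end{proof}

\section{Hardy spaces and Riesz transforms of higher order}

This section covers the whole range of exponents.

\begin{theorem}\label{thm-higher}
For every $0<p\le1$ there is an integer $m$, depending only on $p$, $G$ and $L$, with the following property. A function $f\in L^2(G)$ belongs to $H^p(G)$ if and only if $R_If\in L^p(G)$ for all $|I|\le m$. Moreover,
\[
\|f\|_{H^p}\sim\sum_{|I|\le m}\|R_If\|_p.
\]
\end{theorem}

Fix $p$. We cannot assume in advance that $f\in H^p$, so we measure functions by the quantity
\[
\mm(g)=\int\min\{|g|^p,|g|^2\},
\]
which is finite on $L^2$. It satisfies
\[
\mm(g+g')\le4\mm(g)+4\mm(g'),\qquad\mm(cg)\le\max\{|c|^p,|c|^2\}\,\mm(g).
\]

\subsection{Square function estimates}

Put $\lambda=2Q/p$. For $\varphi\in\Si$ and $f\in L^2$, the Peetre maximal function is
\[
\varphi_t^*f(x)=\sup_{y\in G}\f{|f*\varphi_t(y)|}{(1+d(x,y)/t)^\lambda}.
\]
We define
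\[
S_\varphi f=\Big(\int_0^\infty(\varphi_t^*f)^2\,\f{dt}t\Big)^{1/2},\qquad\mathfrak g_\varphi f=\Big(\int_0^\infty|f*\varphi_t|^2\,\f{dt}t\Big)^{1/2},\qquad S=S_\kappa.
\]
We also set
\[
K_\varphi f=\int_0^\infty f*\varphi_t\,\f{dt}t,\qquad\varphi^\sharp=\int_0^\infty\varphi_t*\kappa\,\f{dt}t.
\]
The first integral converges in $L^2$ by \eqref{eq-orth} and the Cotlar--Stein lemma. The second converges in $\Si$, and $\varphi\mapsto\varphi^\sharp$ is continuous, by Lemma \ref{lem-standard}(b). Since $(K_\varphi f)*\kappa_t=f*(\varphi^\sharp)_t$, we have
\begin{equation}\label{eq-sharp}
S(K_\varphi f)=S_{\varphi^\sharp}f.
\end{equation}

For $u\in L^2(dy\,dt/t)$ let $\mathcal Au(x)=\big(\int_{d(x,y)<t}|u(y,t)|^2d\mu\big)^{1/2}$. We shall use the standard estimate
\begin{equation}\label{eq-tent}
\Big\|\int_0^\infty u(\cdot,t)*\kappa_t\,\f{dt}t\Big\|_{H^p}\les\|\mathcal Au\|_p,
\end{equation}
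which comes from the atomic decomposition of tent spaces \cite{CMS,Ru}; see also \cite[Chapter 7]{FoS}. For $u(\cdot,t)=f*\kappa_t$ we have $\mathcal Au\les Sf$. Hence
\begin{equation}\label{eq-HpS}
\|f\|_{H^p}\les\|Sf\|_p,\qquad f\in L^2.
\end{equation}

\begin{lemma}\label{lem-square}
There is an integer $k$ such that the following hold for $f\in L^2$ and $\varphi\in\Si$.
\begin{enumerate}[\rm(a)]
\item $Sf\in L^2$, and $S_\varphi f+S(K_\varphi f)\les\|\varphi\|_{(k)}Sf$ pointwise.
\item $\mm(f)\les\mm(Sf)$.
\item $\mm(S_\varphi f)\le C_\delta\,\mm(\mathfrak g_\varphi f)+C_\varphi\,\delta^p\,\mm(Sf)$ for $0<\delta\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The identity $\kappa=\kappa*\widetilde\kappa$ gives
\[
\kappa_t^*f(x)^2\les t^{-Q}\int_G(1+d(x,y)/t)^{-2\lambda}|f*\kappa_t(y)|^2dy.
\]
As $2\lambda>Q$, it follows that $\|Sf\|_2\les\|f\|_2$. Next,
\[
1+d(x,y')/s\le(1+d(x,y)/t)\,D((y,t),(y',s)).
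\]
Together with \eqref{eq-Calderon} and \eqref{eq-orth}, this gives, for large $k$,
\[
\varphi_t^*f(x)\les\|\varphi\|_{(k)}\int_0^\infty\min\{s/t,t/s\}\,\kappa_s^*f(x)\,\f{ds}s.
\]
Young's inequality bounds $S_\varphi f$. After increasing $k$, the other bound follows from \eqref{eq-sharp}.

(b) Let $u(\cdot,t)=f*\kappa_t$ and $O=\{Sf>1\}$. Let $E$ be the set of $(y,t)$ such that $O$ occupies more than half of $B(y,t)$. The function $\mathcal A(u1_E)$ vanishes outside $\{\MM1_O>1/2\}$, a set of measure at most $C|O|$. Therefore
\[
\|\mathcal A(u1_E)\|_p^p\les\int_O(Sf)^p+|O|\les\mm(Sf).
\]
By Fubini's theorem,
\[
\iint_{E^c}|u|^2\,\f{dy\,dt}t\les\int_{O^c}(\mathcal Au)^2\les\mm(Sf).
\]
Splitting \eqref{eq-Calderon} accordingly and using \eqref{eq-tent}, we get $f=f_0+f_1$ with $\|f_0\|_p^p+\|f_1\|_2^2\les\mm(Sf)$. This implies (b).

(c) We follow Peetre \cite{Pe}. Compare $f*\varphi_t(y)$ with the $L^{p/2}$ mean of $f*\varphi_t$ over $B(y,\delta t)$ to obtain
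\[
\varphi_t^*f\les\delta^{-\lambda}\MM_{p/2}(f*\varphi_t)+\delta\sum_{j=1}^n(X_j\varphi)_t^*f.
\]
Part (a) handles the last sum. In the first term, split $f*\varphi_t$ into its restrictions to $\{\mathfrak g_\varphi f>1\}$ and to the complement. Apply the Fefferman--Stein vector-valued maximal inequality \cite{GLY} in $L^p$ to the first piece and in $L^2$ to the second.
\end{proof}

Write $\tau_ag(x)=g(xa)$ for right translation. Given $0\ne Z\in V_l$, let $A=-iZ$ be the self-adjoint generator of the group $\tau_{\exp uZ}$ on $L^2(G)$. If $\widehat\psi$ is integrable against all powers of $|u|$, then
\begin{equation}\label{eq-psiA}
\psi(A)=\f1{2\pi}\int_\RR\widehat\psi(u)\,\tau_{\exp uZ}\,du
\end{equation}
also acts on $\Si$. For $\varphi\in\Si$ we have $(\psi(A)\varphi)_t=\psi(t^lA)\varphi_t$ and $\psi(A)(f*\varphi)=f*\psi(A)\varphi$.

\begin{lemma}\label{lem-lines}
Let $\psi\in C_c^\infty(0,\infty)$. If $g\in L^2(G)$ and $1_{(-\infty,0)}(A)g=0$, then
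\[
\mm\Big(\Big(\int_0^\infty|\psi(t^lA)g|^2\,\f{dt}t\Big)^{1/2}\Big)\le C_\psi\,\mm(g).
\]
\end{lemma}

\begin{proof}
Haar measure decomposes along the lines $u\mapsto x\exp uZ$, and $A=-i\,d/du$ on each line. So it suffices to treat $G=\RR$ and $l=1$, with $g$ in the analytic Hardy space $H^2$ of the upper half-plane.

We use an analytic truncation as in \cite{Bo}. Let $\ell=\log^+|g|$, let $\widetilde\ell$ be its Hilbert transform, and put $\theta=e^{-\ell-i\widetilde\ell}$. Then $\theta$ is bounded and analytic, $|\theta|=\min\{1,1/|g|\}$, and
\[
\|1-\theta\|_2^2\le2\|\ell\|_2^2\les\mm(g).
\]
Choose an integer $j\ge2/p$, and set $g_0=g(1-\theta)^j$ and $g_1=g-g_0$. Since $|g_1|\les|g\theta|=\min\{|g|,1\}$, we have $\|g_1\|_2^2\les\mm(g)$. Also
\[
\|g_0\|_p^p\les\int_{|g|>1}|g|^p+\|1-\theta\|_2^2\les\mm(g).
\]
As $g_0\in H^2\cap L^p$, it belongs to the analytic space $H^p$. By classical Littlewood--Paley theory, its square function has $L^p$ norm at most $C\|g_0\|_p$. The square function of $g_1$ is estimated in $L^2$ by Plancherel's theorem.
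\end{proof}

\subsection{Induction on the layers}

\begin{proposition}\label{prop-sequence}
Let $f_i\in L^2(G)$ satisfy $\sup_i\mm(Sf_i)\le1$. If $\mm(R_If_i)\to0$ for every word $I$, then $\mm(Sf_i)\to0$.
\end{proposition}

\begin{proof}
Consider the linear spaces
\[
\NN=\{\varphi\in\Si:\mm(S_\varphi f_i)\to0\},\qquad\NN_0=\{\varphi\in\Si:\mm(K_\varphi f_i)\to0\}.
\]
We have to show that $\kappa\in\NN$. Fix $k$ as in Lemma \ref{lem-square}. By parts (a) and (b) of that lemma, both spaces are closed in $\Si$ for the norm $\|\cdot\|_{(k)}$.

The space $\NN$ is invariant under dilations. It is invariant under right translations, since $S_{\tau_a\varphi}f\le(1+|a|)^\lambda S_\varphi f$. Being closed, it is then invariant under left-invariant derivatives, under the operators \eqref{eq-psiA}, and under right convolution with Schwartz functions. In particular $\varphi\in\NN$ implies $\varphi^\sharp\in\NN$. By \eqref{eq-sharp} and Lemma \ref{lem-square}(b), $\NN\subset\NN_0$. Moreover $K_{X_I\kappa}$ is a constant multiple of $R_I$. Hence
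\begin{equation}\label{eq-N0}
\NN+\operatorname{span}\{X_I\kappa:|I|\ge0\}\subset\NN_0.
\end{equation}

Let $\BB$ be the completion of $\Si/\NN$ in the quotient norm of $\|\cdot\|_{(k)}$, and write $[\varphi]$ for the class of $\varphi$. Right translations induce a strongly continuous representation $\pi$ of $G$ on $\BB$, with $\|\pi(a)\|\le(1+|a|)^k$. For $\zeta\in\mathcal S$,
\[
[\varphi*\zeta]=\Theta_\zeta[\varphi],\qquad\text{where }\ \Theta_\zeta=\int_G\zeta(a)\pi(a^{-1})\,da.
\]

Put $G_l=\exp(V_l\oplus\dots\oplus V_r)$ and $G_{r+1}=\{e\}$. We prove by descending induction on $l$ that
\begin{equation}\label{eq-poly}
\pi|_{G_l}\ \text{is a polynomial with bounded operators as coefficients.}
\end{equation}
The case $l=1$ finishes the proof. Indeed, all moments of $\widetilde\kappa$ vanish, so then $\Theta_{\widetilde\kappa}=0$ and $[\kappa]=\Theta_{\widetilde\kappa}[\kappa]=0$.

For $l=r+1$ there is nothing to prove. Assume \eqref{eq-poly} for $l+1$. Fix $0\ne Z\in V_l$ and put $A=-iZ$. Formula \eqref{eq-psiA}, with $\pi$ in place of $\tau$, defines $\psi(A)$ on $\BB$. For closed $E\subset\RR$, let $\BB(E)$ be the closed subspace of those $v\in\BB$ with $\psi(A)v=0$ for all $\psi\in C_c^\infty(\RR\setminus E)$. Equivalently, the Fourier transform of $u\mapsto\pi(\exp uZ)v$ is supported in $E$. We shall show that $\BB=\BB(\{0\})$.

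\medskip
\noindent\textbf{Step 1: each $\Theta_\zeta$ preserves each $\BB(E)$.}
The commutator
\[
c(u,a)=\exp(uZ)\,a^{-1}\exp(-uZ)\,a
\]
lies in $G_{l+1}$ and is polynomial in $(u,a)$. By the induction hypothesis,
\[
\pi(\exp uZ)\Theta_\zeta\pi(\exp(-uZ))=\int_G\zeta(a)\pi(c(u,a))\pi(a^{-1})\,da=\sum_ju^j\Theta^{(j)},
\]
a finite sum with bounded coefficients. Thus
\[
\pi(\exp uZ)\Theta_\zeta v=\sum_ju^j\Theta^{(j)}\pi(\exp uZ)v.
\]
Neither multiplication by $u^j$ nor a bounded operator enlarges the support of a Fourier transform, and the claim follows. This type of argument is familiar from local spectral theory \cite{CF}.

\medskip
\noindent\textbf{Step 2: $[\kappa]\in\BB([-R,R])$ for some $R$.}
Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put $\theta_R(\xi)=(1-\chi(\xi/R))/\xi$. The function $\theta_1$ and all its derivatives are in $L^2$, so \eqref{eq-psiA} applies to $\theta_R$. By scaling, $\theta_R(A)$ has norm $O(1/R)$ on $\BB$ for $R\ge1$. Since $A\kappa=\kappa*A\widetilde\kappa$,
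\[
[\kappa]=\chi(A/R)[\kappa]+\theta_R(A)\Theta_{A\widetilde\kappa}[\kappa].
\]
For large $R$ this equation gives the convergent series
\[
[\kappa]=\sum_{j\ge0}\big(\theta_R(A)\Theta_{A\widetilde\kappa}\big)^j\chi(A/R)[\kappa].
\]
By Step 1, all its terms lie in $\BB([-R,R])$.

\medskip
\noindent\textbf{Step 3: $g(A)\kappa\in\NN_0$ for every $g\in C_c^\infty(\RR)$.}
Let $\chi_1\in C_c^\infty(\RR)$ equal $1$ near $[-R,R]$. By Step 2, $\kappa-\chi_1(A)\kappa\in\NN$. Hence
\[
P(A)\kappa-(P\chi_1)(A)\kappa\in\NN
\]
for every polynomial $P$, and the same holds with $g$ in place of $P$. Each power of $Z$ is a linear combination of the $X_I$. So \eqref{eq-N0} shows that $(P\chi_1)(A)\kappa\in\NN_0$.

Choose polynomials $P_j$ converging to $g$, with all derivatives, on the support of $\chi_1$. Then $(P_j\chi_1)(A)\kappa\to(g\chi_1)(A)\kappa$ in $\mathcal S$. Since $\NN_0$ is closed and contains $\NN$, the claim follows.

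\medskip
\noindent\textbf{Step 4: $[\kappa_s]\in\BB(\{0\})$ for every $s>0$.}
Let $g,\psi\in C_c^\infty(0,\infty)$ and $\varphi=g(A)\kappa$. The functions
\[
K_\varphi f_i=\int_0^\infty g(s^lA)(f_i*\kappa_s)\,\f{ds}s
\]
satisfy the hypothesis of Lemma \ref{lem-lines}, and $\mm(K_\varphi f_i)\to0$ by Step 3. Furthermore,
\[
\psi(t^lA)K_\varphi f_i=f_i*\zeta_t,\qquad\zeta=\int_0^\infty\psi(A)g(s^lA)\kappa_s\,\f{ds}s.
\]
Only a compact range of $s$ contributes, so $\zeta\in\Si$. Lemma \ref{lem-lines} gives $\mm(\mathfrak g_\zeta f_i)\to0$. Letting $i\to\infty$ and then $\delta\to0$ in Lemma \ref{lem-square}(c), we get $\zeta\in\NN$. In other words,
\begin{equation}\label{eq-tensor}
\int_0^\infty H(A,s^lA)[\kappa_s]\,\f{ds}s=0
\end{equation}
for $H(\xi,\xi')=\psi(\xi)g(\xi')$.

If $H$ is supported in a fixed compact subset of $(0,\infty)^2$, the left side of \eqref{eq-tensor} has norm at most $C\|H\|_{C^{k+2}}$. Sums of tensor products are dense in $C_c^\infty((0,\infty)^2)$, so \eqref{eq-tensor} holds for all $H$ in that space. The choice $H(\xi,\xi')=\psi(\xi)g(\xi'/\xi)$ gives
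\[
\int_0^\infty g(s^l)\,\psi(A)[\kappa_s]\,\f{ds}s=0.
\]
As $g$ is arbitrary and $s\mapsto[\kappa_s]$ is continuous, $\psi(A)[\kappa_s]=0$ for all $s$. Replacing $Z$ by $-Z$ gives the same conclusion for $\psi\in C_c^\infty(-\infty,0)$.

\medskip
\noindent\textbf{Step 5: end of the induction.}
For $\varphi\in\Si$, the second formula in \eqref{eq-Calderon} reads
\[
[\varphi]=\int_0^\infty\Theta_{\kappa_s*\varphi}[\kappa_s]\,\f{ds}s.
\]
Steps 1 and 4 now show that $\BB=\BB(\{0\})$. Each orbit $u\mapsto\pi(\exp uZ)v$ is $O((1+|u|)^k)$ and has Fourier transform supported at $0$. It is therefore a polynomial of degree at most $k$. By Lagrange interpolation, $\pi(\exp uZ)$ is a polynomial in $u$ with bounded coefficients.

Let $Z_1,\dots,Z_d$ be a basis of $V_l$. Every $a\in G_l$ can be written as
\[
a=\exp(u_1Z_1)\cdots\exp(u_dZ_d)\,a',
\]
where $u_1,\dots,u_d$ and $a'\in G_{l+1}$ depend polynomially on $a$. This proves \eqref{eq-poly} for $l$.
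\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-higher}]
We claim that there is an integer $m$ such that
\begin{equation}\label{eq-modular}
\mm(Sf)\le m\sum_{|I|\le m}\mm(R_If),\qquad f\in L^2.
\end{equation}
Otherwise, for each $i$ some $f_i$ violates \eqref{eq-modular} with $m=i$. Then $0<\mm(Sf_i)<\infty$ by Lemma \ref{lem-square}(a). Replacing $f_i$ by $f_i\circ\delta_t$ multiplies both sides by $t^{-Q}$, so we may assume $\mm(Sf_i)=1$. But then $\mm(R_If_i)\to0$ for every $I$, which contradicts Proposition \ref{prop-sequence}.

Apply \eqref{eq-modular} to $cf$, with $c>0$, and divide by $c^p$. This gives
\[
\int_G\min\{(Sf)^p,c^{2-p}(Sf)^2\}\le m\sum_{|I|\le m}\|R_If\|_p^p.
\]
Letting $c\to\infty$ and using \eqref{eq-HpS}, we obtain $\|f\|_{H^p}\les\sum_{|I|\le m}\|R_If\|_p$. The reverse inequality follows from \eqref{eq-Hp} and the boundedness of $R_I$ on $H^p$.
\end{proof}

\section{Applications}

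\subsection{The conjecture of Christ and Geller}

The adjoint $R_j^*=-L^{-1/2}X_j$ preserves $\Si$. For finite complex measures $f$ and $\sigma_j$, we write $R_jf=\sigma_j$ if
\[
\langle f,R_j^*\varphi\rangle=\langle\sigma_j,\varphi\rangle\quad\text{for all }\varphi\in\Si.
\]
This holds in particular when $R_jf=\sigma_j$ as tempered distributions. We denote the total variation norm by $\|\cdot\|_1$.

\begin{theorem}\label{thm-CG}
Let $f$ be a finite measure on a stratified group $G$. Then $f\in H^1(G)$ if and only if $R_1f,\dots,R_nf$ are finite measures. In that case all these measures are absolutely continuous, and
\[
\|f\|_{H^1}\sim\|f\|_1+\sum_{j=1}^n\|R_jf\|_1.
\]
In particular, $H^1(G)=\{f\in L^1(G):R_jf\in L^1(G),\ 1\le j\le n\}$.
\end{theorem}

\begin{proof}
Suppose that $R_jf=\sigma_j$. Take $0\le\eta\in C_c^\infty(G)$ with integral $1$, and let $f^\varepsilon=\eta_\varepsilon*f\in L^1\cap L^2$. Left convolution preserves $\Si$ and commutes with $R_j^*$. So the $L^2$ functions $R_jf^\varepsilon$ and $\eta_\varepsilon*\sigma_j$ agree on $\Si$, and hence are equal. Theorem \ref{thm-first} with $p=1$ gives
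\[
\|f^\varepsilon\|_{H^1}\les\|f\|_1+\sum_j\|\sigma_j\|_1.
\]
As $\varepsilon\to0$, the functions $e^{-tL}f^\varepsilon=\eta_\varepsilon*e^{-tL}f$ converge pointwise to $e^{-tL}f$. By Fatou's lemma the same bound holds for $\|f\|_{H^1}$. The other assertions follow from the boundedness of $R_j$ on $H^1\subset L^1$.
\end{proof}

\subsection{Decomposition of BMO}

For $g\in L^\infty$, let $R_j^*g$ be the element of BMO which represents the functional $f\mapsto\int gR_jf$ on $H^1$.

\begin{theorem}\label{thm-BMO}
A function $b$ belongs to $\mathrm{BMO}(G)$ if and only if, modulo constants,
\[
b=g_0+\sum_{j=1}^nR_j^*g_j\qquad\text{with }g_0,\dots,g_n\in L^\infty(G).
\]
The infimum of $\sum_{j=0}^n\|g_j\|_\infty$ over these representations is comparable to $\|b\|_{\mathrm{BMO}}$.
\end{theorem}

\begin{proof}
We use the duality argument of \cite{FS}. By Theorem \ref{thm-CG}, the map $f\mapsto(f,R_1f,\dots,R_nf)$ is an isomorphism of $H^1$ onto a subspace of $(L^1)^{n+1}$. A function $b\in\mathrm{BMO}$ defines a functional of norm at most $C\|b\|_{\mathrm{BMO}}$ on this subspace. A Hahn--Banach extension of it is the required vector $(g_0,\dots,g_n)$. The converse holds because each $R_j$ maps $H^1$ boundedly into $L^1$.
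\end{proof}

\end{document}
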